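\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\bmu}{\bar\mu}
\DeclareMathOperator{\len}{length}

\title{Durfee's inequality for surface singularities in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Durfee conjectured in 1978 that the Milnor number of an isolated surface singularity in three-space is at least six times its geometric genus. Over the complex numbers this was proved recently. We prove it over an algebraically closed field of any characteristic, including $2$ and $3$. In positive characteristic the Milnor number $\mu$ is the number $\bmu$ of vanishing cycles plus a Swan conductor, and we show that the Swan conductor is not needed: a singularity of multiplicity $m\ge2$ satisfies $6p_g+(m-1)/2\le\bmu\le\mu$. The constant $6$ is optimal in every characteristic.
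\end{abstract}

\maketitle

\section{Introduction}

We compare the geometric genus $p_g$ and the Milnor number $\mu$ of an isolated hypersurface singularity $f\in k[[x,y,z]]$, where $k$ is an algebraically closed field of characteristic $p\ge 0$. For $k=\mathbb C$, Durfee \cite{Dur78} conjectured that $6p_g\le\mu$. He stated this for complete intersections, but it fails in higher codimension \cite{KN12}. For hypersurfaces it was proved for double points \cite{Tom93}, triple points \cite{Ash92}, weighted homogeneous singularities \cite{XY93}, suspensions of plane branches \cite{Nem98} and absolutely isolated singularities \cite{MH00}. The weak form of the conjecture, with constant $4$, was proved for all hypersurfaces in \cite{KoN17}. The general complex case was settled only recently. We refer to \cite[\S1]{LYZ26} for the work of J.~Liu, Tang, Du and Liu--Yau--Zhang, which includes the refinement $6p_g\le\mu-m+1$ in multiplicity $m$ and extensions to higher dimension.

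Our main result is Durfee's inequality in every positive characteristic. There are two candidates for the Milnor number in this setting. One is the colength $\mu(f)$ of the Jacobian ideal, which depends on the equation $f$ and may be infinite. The other is the number $\bmu$ of $\ell$-adic vanishing cycles, which depends only on the surface and satisfies $\bmu\le\mu(f)$ (see \S\ref{sec2}). We prove the inequality for the smaller one. Precisely, Theorem \ref{main} states that
$$6p_g+\frac{m-1}{2}\le\bmu .$$
As an application we obtain a lower bound for $p_g$ in terms of the resolution graph.

The proof does not lift the singularity to characteristic zero. We express $\bmu$ through the zeros of a general $1$-form on a resolution. In characteristic $p$ this form can lose its residue along an exceptional curve, and it may then have zeros of high multiplicity on that curve. We control these zeros by following the residues modulo $p$ through the resolution graph.

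The results are stated in Section \ref{sec3}. Section \ref{sec4} reduces them to three propositions, which are proved in Section \ref{sec5}.

Note that \cite{LYZ26} also works modulo $p$, but with primes that are large in terms of a given complex germ. Here the characteristic is fixed and the germ is arbitrary. Our argument is valid for $k=\mathbb C$ as well, where its lower order term is weaker than the known one.

\section{Milnor number and geometric genus}\label{sec2}

Let $\mathfrak m$ be the maximal ideal of $k[[x,y,z]]$, and let $f\in\mathfrak m^2$ have order $m$. We assume that $X=\operatorname{Spec}k[[x,y,z]]/\langle f\rangle$ has an \emph{isolated singularity}, that is, $\langle f,f_x,f_y,f_z\rangle$ has finite colength. Then $X$ is a normal Gorenstein surface. The \emph{Milnor number} of $f$ is
$$\mu(f):=\dim_k k[[x,y,z]]/\langle f_x,f_y,f_z\rangle .$$

\subsection{Invariants of a resolution}\label{sec21}

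We first choose a projective model. By \cite{BGM12}, a sufficiently high jet of $f$ determines $X$ up to isomorphism. If $\mu(f)<\infty$, it also determines $f$ up to a change of coordinates. Let $j$ be the order of such a jet, and let $N\ge j+2$. Add to the $j$-jet a general polynomial with terms of degrees $j+1,\dots,N$, and homogenize to a form $F(x_0,x,y,z)$.

The added forms separate $1$-jets at every point of $\mathbb P^3$ other than the origin $o$. By a dimension count, $V:=\{F=0\}$ is therefore smooth outside $o$. Its completion at $o$ is $X$.

Choose a projective resolution $\pi\colon S\to V$ which is an isomorphism outside $o$ (see \cite{Lip78}). We require that the reduced exceptional divisor $E$ has simple normal crossings and that $\mathfrak m\cO_S=\cO_S(-Z)$ is invertible. The divisor $E$ is connected. The letter $C$ always denotes a component of $E$, and $g_C$ is its genus. Let $\nu$ be the number of double points of $E$, and put
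$$p_g:=\dim_k R^1\pi_*\cO_S,\qquad K:=K_S-\pi^*K_V,\qquad \chi(E):=\sum_C(2-2g_C)-\nu .$$
Here $K$ is an integral cycle supported on $E$. We define
\begin{equation}\label{laufer}
\bmu:=12p_g+K^2+\chi(E)-1 .
\end{equation}
Blowing up a point of $E$ does not change $K^2+\chi(E)$, so $\bmu$ depends only on $X$. For $k=\mathbb C$ the equality $\bmu=\mu(f)$ is Laufer's formula \cite{Lau77}.

A smooth surface of degree $N$ has Euler number $e_N=N^3-4N^2+6N$, and it has the same $\chi(\cO)$ and $K^2$ as $V$. Moreover $\chi(\cO_S)=\chi(\cO_V)-p_g$ and $K_S^2=K_V^2+K^2$. Noether's formula thus gives $c_2(S)=e_N-12p_g-K^2$, that is,
\begin{equation}\label{noether}
c_2(S)-\chi(E)=e_N-\bmu-1 .
\end{equation}

\subsection{Vanishing cycles}\label{sec22}

The number $\bmu$ is the analogue of the invariant $2\delta-r+1$ of a plane curve (cf.\ \cite{Del73}, \cite{MHW01}). The following proposition combines Laufer's argument with Deligne's formula for the Milnor number.

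\begin{proposition}\label{deligne}
Assume $\mu(f)<\infty$. Let $\Phi$ be the space of $\ell$-adic vanishing cycles of $F/x_0^N$ at $o$, where $\ell\ne p$. Then $\bmu=\dim\Phi$ and $\mu(f)=\bmu+\operatorname{Sw}(\Phi)$. In particular $\bmu\le\mu(f)$ for every equation $f$ of $X$.
\end{proposition}

\begin{proof}
Over a neighbourhood of $t=0$, the proper family $F=tx_0^N$ is smooth except at the isolated critical point $o$. Its vanishing cycles are concentrated in degree $2$, so $\dim\Phi=e_N-\chi(V)$, where $\chi$ is the $\ell$-adic Euler characteristic. Since $\chi(V)=c_2(S)-\chi(E)+1$, formula \eqref{noether} gives $\dim\Phi=\bmu$. By \cite[Th\'eor\`eme 2.4]{Del73}, the Milnor number equals $\dim\Phi$ plus the Swan conductor $\operatorname{Sw}(\Phi)\ge0$.
\end{proof}

\begin{remark}
The two numbers can differ. For $p=2$ the equation $f=z^2+x^3+y^3$ defines a rational double point of type $D_4$, so $\bmu=4$. However, $\mu(f)=\infty$ and $\mu((1+z)f)=8$.
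\end{remark}

\section{Durfee's inequality and its consequences}\label{sec3}

\begin{theorem}\label{main}
Let $k$ be an algebraically closed field of any characteristic, and let $f\in k[[x,y,z]]$ define an isolated singularity of multiplicity $m\ge2$. Then
$$\bmu-6p_g\ge\frac{m-1}{2}.$$
\end{theorem}

The following corollaries are immediate from Proposition \ref{deligne} and formula \eqref{laufer}, respectively.

\begin{corollary}\label{cor1}
In every characteristic, $6p_g<\mu(f)$.
\end{corollary}

\begin{corollary}\label{cor2}
In every characteristic, $6p_g\ge\frac{m+1}{2}-K^2-\chi(E)$.
\end{corollary}

\begin{remark}
(1) The constant $6$ cannot be improved in any characteristic. If $p\nmid m$, then $f=x^m+y^m+z^m$ has $\mu=\bmu=(m-1)^3$ and $p_g=\binom m3$.

(2) Let $p>0$ and $\mu(f)<\infty$. For $g\in\mathfrak m$ the series $f+g^p$ has the same Jacobian ideal as $f$, although it may define a different surface. Corollary \ref{cor1} bounds the geometric genus of all these surfaces by $\mu(f)/6$.

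(3) The examples in (1) have $\bmu-6p_g=m-1$, which is the minimum over $\mathbb C$. We do not prove this sharper lower order term in positive characteristic, and we do not treat higher dimensions.
\end{remark}

\section{Logarithmic forms and the resolution graph}\label{sec4}

In this section we state the three steps of the proof of Theorem \ref{main}.

\medskip
\noindent{\bf Notation.}
\[
\begin{array}{ll}
\cE & \text{the bundle }\Omega^1_S(\log E),\\
M & \text{the cycle }K+E,\\
U_C & \text{the coefficient of }C\text{ in a cycle }U\text{ supported on }E,\\
z_C,\ h_C & z_C:=Z_C\ge1\text{ and }h_C:=-Z\cdot C\ge0,\\
P & \text{a double point of }E\text{, lying on two components }C,C',\\
n_P & \gcd(z_C,z_{C'}),\\
q(\alpha,\beta) & \text{the positive definite form }\alpha^2+\alpha\beta+\beta^2 .
\end{array}
\]
By adjunction, $M\cdot C$ is $2g_C-2$ plus the number of double points on $C$. We also have
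$$\sum_Cz_Ch_C=-Z^2=m,\qquad \chi(E)=\nu-M\cdot E .$$

A \emph{system of lines} is a choice of a line subbundle $L_C\subset\cE|_C$ for every $C$. Given such a system, we put $\lambda_C:=\deg L_C$. We put $\varepsilon_P:=1$ if $L_C$ and $L_{C'}$ have different fibres at $P$, and $\varepsilon_P:=0$ otherwise.

The first step is the only one that uses the embedding in three-space. Over $\mathbb C$, the cycles $A$ and $B$ below correspond to the exponents of Hsiang and Pati \cite{HP85}.

\begin{proposition}\label{p1}
There are a system of lines and effective cycles $W,D$ supported on $E$ such that, with $A:=Z+W$ and $B:=A+D$,
$$\bmu+1\ \ge\ -M^2+M\cdot(A+2B)-(A^2+A\cdot B+B^2)-\sum_C\lambda_CD_C+\sum_P\varepsilon_P\min(D_C,D_{C'}).$$
\end{proposition}

The second step estimates the terms that involve neither $W$ nor $D$.

\begin{proposition}\label{p2}
We have
$$K^2-M^2+\chi(E)+3M\cdot Z+3m\ \ge\ m+\sum_C\frac{h_C}{z_C}+\sum_P\frac{n_P^2}{z_Cz_{C'}} .$$
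\end{proposition}

The third step shows that the last sum compensates for all the remaining terms. Given a system of lines and real numbers $w_C,d_C\ge0$, put $y_C:=w_C+d_C$ and
\begin{align*}
\Gamma_C&:=z_C\big(3(M\cdot C+2h_C)\,w_C+(2M\cdot C+3h_C-\lambda_C)\,d_C\big),\\
T_P&:=z_Cz_{C'}\,q(w_C-w_{C'},\,y_C-y_{C'})+\frac{n_P^2}{z_Cz_{C'}}+\varepsilon_Pn_P\min(d_C,d_{C'}).
\end{align*}

\begin{proposition}\label{p3}
For every system of lines and all $w_C,d_C\ge0$,
$$\sum_C\Gamma_C+\sum_PT_P\ge0 .$$
\end{proposition}

\section{Proofs of the results}\label{sec5}

We first deduce Theorem \ref{main} from the three propositions. Take the data of Proposition \ref{p1}, and put $Y:=W+D$, $w_C:=W_C/z_C$ and $d_C:=D_C/z_C$. Substituting $A=Z+W$ and $B=Z+Y$ gives
\begin{multline}\label{expand}
M\cdot(A+2B)-(A^2+A\cdot B+B^2)-\sum_C\lambda_CD_C\\
=3M\cdot Z+3m+\sum_C\Gamma_C-(W^2+W\cdot Y+Y^2).
\end{multline}
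For every $C$ we have $-z_CC^2=h_C+\sum_{P\in C}z_{C'}$. Hence any real cycle $U=\sum_C z_Cu_CC$ satisfies
$$-U^2=\sum_Pz_Cz_{C'}(u_C-u_{C'})^2+\sum_Cz_Ch_Cu_C^2 .$$
Polarizing this identity and using $q\ge0$, we obtain
\begin{equation}\label{energy}
-(W^2+W\cdot Y+Y^2)\ge\sum_Pz_Cz_{C'}\,q(w_C-w_{C'},\,y_C-y_{C'}).
\end{equation}
Moreover $\min(D_C,D_{C'})\ge n_P\min(d_C,d_{C'})$.

Now add $K^2+\chi(E)$ to both sides of Proposition \ref{p1}. By \eqref{laufer} the left side becomes $2(\bmu+1)-12p_g$. Applying \eqref{expand}, \eqref{energy} and Proposition \ref{p2} to the right side gives
$$2(\bmu+1)-12p_g\ \ge\ m+\sum_C\frac{h_C}{z_C}+\sum_C\Gamma_C+\sum_PT_P .$$
Some $h_C$ is positive, so by Proposition \ref{p3} the right side is greater than $m$. The left side is an integer, and hence at least $m+1$. This is Theorem \ref{main}. \qed

\subsection{Proof of Proposition \ref{p1}}\label{sec51}

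Let $H$ denote the hyperplane class and its pull-back to $S$.

\smallskip
\emph{A general $1$-form.} The bundle $\Omega^1_{\mathbb P^3}(2)$ is globally generated, and its sections correspond to alternating forms on $k^4$. Let $\sigma$ be a general section. It has the following properties.
\begin{itemize}
\item It has no zero on $\mathbb P^3$, since the alternating form is nondegenerate.
\item Its image in $\Omega^1_V(2)$ has finitely many zeros on $V\setminus\{o\}$, by a dimension count.
\item Its image $s$ in $\cE(2H)$ vanishes along each $C$ to the smallest order attained by the pull-backs of $1$-forms regular at $o$.
\end{itemize}
Let $A_C$ be this order and $A:=\sum A_CC$. The differential of a local section of $\cO_S(-Z)$ lies in $\cE(-Z)$. This applies to $dx,dy,dz$, so $W:=A-Z$ is effective. From now on we regard $s$ as a section of $\cE(2H-A)$. Its zero scheme is finite. Let $I$ be the ideal of the part of this scheme supported on $E$.

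The residue sequence gives $c(\cE)=c(\Omega^1_S)\prod_C(1-C)^{-1}$. Hence $c_1(\cE)=(N-4)H+M$ and $c_2(\cE)=c_2(S)-\chi(E)$. By \eqref{noether}, the zero scheme of $s$ has length
\begin{equation}\label{count1}
c_2(\cE(2H-A))=N^3-2N^2+2N-(\bmu+1)-M\cdot A+A^2 .
\end{equation}

\emph{A second count.} The rank two bundle $Q:=\Omega^1_{\mathbb P^3}(2)/\cO\sigma$ has Chern class $1+2H+2H^2$. The differential $dF$ defines a section of $Q(N-2)|_V$. Let $s'$ be its pull-back to $S$. Outside $E$ the sections $s$ and $s'$ have the same zero scheme, because both are defined by the coefficients of $\sigma\wedge dF$.

Near $E$ the zero ideal of $s'$ is $\cO_S(-G)\,\mathfrak b$, where $G$ is a cycle supported on $E$ and $\mathfrak b$ is an ideal of finite colength cosupported on $E$. As a section of $\pi^*Q((N-2)H-G)$, the section $s'$ has a finite zero scheme, of length $N^3-2N^2+2N+G^2$. We compare this with \eqref{count1} and cancel the zeros outside $E$:
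\begin{equation}\label{count2}
\bmu+1=-G^2-M\cdot A+A^2+\len(\cO_S/\mathfrak b)-\len(\cO_S/I).
\end{equation}

\emph{Comparison of $I$ and $\mathfrak b$.} Trivialize $\cO(1)$ near $o$, and complete $\sigma$ to a local basis $\sigma,\sigma_1,\sigma_2$ of $\Omega^1_{\mathbb P^3}$. Write $dF=u_0\sigma+u_1\sigma_1+u_2\sigma_2$. Then $\langle u_1,u_2\rangle\cO_S=\cO_S(-G)\mathfrak b$ near $E$.

The Poincar\'e residue $\omega$ of $\sigma\wedge\sigma_1\wedge\sigma_2/F$ generates $\omega_V$ at $o$. As a rational section of $\det\cE$ it has divisor $M$ near $E$. On $V\setminus\{o\}$ we have
$$\sigma\wedge\sigma_1=\pm u_2\,\omega,\qquad\sigma\wedge\sigma_2=\pm u_1\,\omega .$$
By the choice of $A$, the forms $\sigma_1,\sigma_2$ pull back to sections $s_1,s_2$ of $\cE(-A)$. The coefficients of $s\wedge s_1$ and $s\wedge s_2$ are therefore regular and lie in $I$. They generate the ideal $\cO_S(-D)\mathfrak b$, where
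$$D:=M+G-2A .$$
Thus $D$ is effective and $\cO_S(-D)\mathfrak b\subset I$. The module $(I+\cO_S(-D))/I$ is locally cyclic and killed by $\mathfrak b$, so
\begin{equation}\label{count3}
\len(\cO_S/I)\le\len(\cO_S/\mathfrak b)+\len(\cO_D/I\cO_D).
\end{equation}

\emph{The zeros on $D$.} The restriction $s|_C$ is a nonzero map $\cO_C(A)\to\cE|_C$. Let $L_C$ be the saturation of its image. Then $\len(\cO_C/I\cO_C)=\lambda_C-A\cdot C$. We claim that
\begin{equation}\label{count4}
\len(\cO_D/I\cO_D)\le\sum_CD_C(\lambda_C-A\cdot C)-\sum_P\varepsilon_P\min(D_C,D_{C'}).
\end{equation}
At each point of $S$, the length of $\cO_U/I\cO_U$ is subadditive in the effective divisor $U$. This gives \eqref{count4} without the last sum.

Now suppose that $\varepsilon_P=1$. Let $e$ and $e'$ be the orders of vanishing of $s|_C$ and $s|_{C'}$ at $P$. Both are positive, since otherwise $s(P)$ would span both fibres. Write $\widehat\cO_{C+C',P}=k[[u,v]]/\langle uv\rangle$, where $u$ is a parameter on $C$ and $v$ is a parameter on $C'$. The leading coefficient vectors of $s$ on the two branches are linearly independent. So in this ring $I$ contains two elements congruent to $u^e$ and $v^{e'}$ modulo $\langle u^{e+1},v^{e'+1}\rangle$. By Nakayama's lemma it contains $\langle u^e,v^{e'}\rangle$, which has colength $e+e'-1$.

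Near $P$, decompose $D$ into $\min(D_C,D_{C'})$ copies of $C+C'$ and some copies of a single component. Each copy of $C+C'$ improves the previous estimate by one. This proves \eqref{count4}.

Finally, $G=A+B-M$ and $A^2+A\cdot D=A\cdot B$. Hence
$$-G^2-M\cdot A+A^2+A\cdot D=-M^2+M\cdot(A+2B)-(A^2+A\cdot B+B^2),$$
and the proposition follows from \eqref{count2}, \eqref{count3} and \eqref{count4}. \qed

\subsection{Proof of Proposition \ref{p2}}\label{sec52}

We average the Riemann--Roch formula over the cycles $\lfloor tZ\rfloor$. Similar expressions occur in the formulas for the base change conductor of a curve, cf.\ \cite{EHN15}.

The vanishing $R^1\pi_*\omega_S=0$ holds for surfaces in every characteristic \cite[Theorem 2.3]{Lip78}. The fibres of $\pi$ have dimension at most one, so $H^1(U,\omega_S|_U)=0$ for every effective cycle $U$ supported on $E$. Therefore
\begin{equation}\label{rr}
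K\cdot U-U^2=2\chi(\omega_S|_U)\ge0 .
\end{equation}
We apply this to $U_t:=\lfloor tZ\rfloor=tZ-\sum_C\{tz_C\}C$ for $0\le t\le1$, where $\{\cdot\}$ is the fractional part. For positive integers $a,b$, the Fourier expansion of $\{\cdot\}$ gives the classical integrals
$$\int_0^1\{at\}\,dt=\frac12,\qquad\int_0^1\{at\}\{bt\}\,dt=\frac14+\frac{\gcd(a,b)^2}{12ab}.$$
Put
$$r:=\sum_Ch_C=-Z\cdot E,\qquad\eta:=\sum_C\frac{h_C}{z_C},\qquad\gamma:=\sum_P\frac{n_P^2}{z_Cz_{C'}} .$$
Using $\sum_CC^2=E^2-2\nu$, we find
\begin{align*}
\int_0^1K\cdot U_t\,dt&=\tfrac12K\cdot(Z-E)=\tfrac12\big(M\cdot(Z-E)+r+E^2\big),\\
\int_0^1U_t^2\,dt&=-\frac m3+\frac r2+\frac\eta6+\frac{E^2}4+\frac{E^2-2\nu+2\gamma}{12}.
\end{align*}
Integrating \eqref{rr} and multiplying by $6$ therefore gives
$$3M\cdot(Z-E)+E^2+\nu+2m\ge\eta+\gamma .$$
On the other hand, $K=M-E$ and $\chi(E)=\nu-M\cdot E$ imply that $K^2-M^2+\chi(E)=-3M\cdot E+E^2+\nu$. The proposition follows. \qed

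\subsection{Residues of a system of lines}\label{sec53}

The residue along $C$ gives an exact sequence
$$0\to\omega_C(E-C)\to\cE|_C\to\cO_C\to0 .$$
We call $C$ \emph{residual} if the map $L_C\to\cO_C$ is nonzero. Otherwise $L_C=\omega_C(E-C)$. Thus
\begin{equation}\label{degree}
\lambda_C\le0\ \text{ if $C$ is residual},\qquad\lambda_C=M\cdot C\ \text{ otherwise}.
\end{equation}

At a double point $P$, the residues along $C$ and $C'$ identify the fibre of $\cE$ with $k^2$. We say that $L_C$ is \emph{aligned at $P$} if its fibre is spanned by the image of $(z_C/n_P,\,z_{C'}/n_P)$. This image is nonzero because the two integers are coprime. If $\varepsilon_P=0$, then $L_C$ is aligned at $P$ exactly when $L_{C'}$ is.

If $C$ is not residual, the fibre of $L_C$ at $P$ is spanned by $(0,1)$. In this case
\begin{equation}\label{aligned}
L_C\text{ is aligned at }P\iff p\text{ divides }z_C/n_P .
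\end{equation}
For $p=0$ the condition on the right never holds.

The next lemma is a logarithmic form of the Camacho--Sad index formula \cite{CS82}.

\begin{lemma}\label{residue}
Let $\vartheta$ be a section of $\cE|_C$ with residue $1$ along $C$. For a double point $P\in C$, let $\rho_P\in k$ be the residue of $\vartheta(P)$ along $C'$. Then $C^2+\sum_{P\in C}\rho_P=0$ in $k$.
\end{lemma}

\begin{proof}
Choose a rational function $\varphi$ on $S$ with divisor $C+R$, where $C$ is not a component of $R$. Then $R\cdot C=-C^2$, and $\vartheta-(d\log\varphi)|_C$ is a rational $1$-form on $C$. Near a point of $C$ write $\varphi=u\psi$, where $u$ is a local equation of $C$. There the form equals
$$(\vartheta-d\log u)-d\log(\psi|_C).$$
The first term has residue $\rho_P$ at a double point $P$ and is regular at other points. The residues of the terms $d\log(\psi|_C)$ add up to $R\cdot C$. The residue theorem on $C$ gives the lemma.
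\end{proof}

\subsection{Proof of Proposition \ref{p3}}\label{sec54}

We prune the resolution graph. Delete a component $C$ if it is rational, has $h_C=0$, and meets the other remaining components in exactly one point. Repeat this as long as possible. The components that remain form the \emph{core}. It is connected, and it contains every component with $h_C>0$.

For a deleted component $C$, let $P(C)$ be the point just mentioned and let $C^+$ be the other component through $P(C)$. We call $C$ a \emph{child} of $C^+$. The children of a deleted component were deleted before it. So we can define recursively, for deleted $C$,
$$R_C:=\Gamma_C+T_{P(C)}+\sum_jR_{C_j},$$
where $C_j$ runs over the children of $C$. Every $T_P$ is nonnegative, so it suffices to prove that
\begin{equation}\label{goal}
\Gamma_C+\sum_jR_{C_j}\ge0\quad\text{for every }C\text{ in the core}.
\end{equation}

\begin{lemma}\label{branch}
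For every deleted component $C$ there is a number $\kappa\in\{1,2\}$ such that
$$R_C\ge-n_{P(C)}\,(3w_{C^+}+\kappa\,d_{C^+}),$$
and such that $\kappa=2$ only if $L_{C^+}$ is aligned at $P(C)$.
\end{lemma}

\begin{proof}
We use induction in the order of deletion. Let $C_1,\dots,C_t$ be the children of $C$, where $t\ge0$, and let $\kappa_1,\dots,\kappa_t$ be the numbers given by the lemma for them. Write
$$P=P(C),\quad P_j=P(C_j),\quad z=z_C,\quad z_j=z_{C_j},\quad z^+=z_{C^+}.$$
Put $a:=z/n_P$ and $a_j:=z/n_{P_j}$. These are the orders of $z^+/z$ and $z_j/z$ in $\mathbb Q/\mathbb Z$. Since $h_C=0$,
\begin{equation}\label{balance}
C^2+\frac{z^+}{z}+\sum_j\frac{z_j}{z}=0 .
\end{equation}
In particular $a$ divides the least common multiple of the $a_j$.

We have $M\cdot C=t-1$, so the induction hypothesis gives
$$\Gamma_C+\sum_jR_{C_j}\ge-z\,(3\xi\,w_C+\zeta\,d_C),$$
where
$$\xi:=1-\sum_j\Big(1-\frac1{a_j}\Big),\qquad\zeta:=2+\lambda_C-\sum_j\Big(2-\frac{\kappa_j}{a_j}\Big).$$
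If at least two of the $a_j$ exceed $1$, then $\xi\le0$. Otherwise \eqref{balance} shows that $\xi=1/a$ and that $a_j\le a$ for all $j$. In both cases $\xi\le1/a$. We claim that
\begin{equation}\label{claim}
\zeta\le\frac1a,\qquad\text{or}\qquad\zeta\le\frac2a\ \text{ and }L_C\text{ is aligned at }P .
\end{equation}

\emph{Case 1: $C$ is residual.} Then $\lambda_C\le0$ and
$$\zeta=2\xi+\lambda_C-\sum_{j:\,\kappa_j=1}\frac1{a_j}.$$
If $\xi\le0$, then $\zeta\le0$. So assume that $\xi=1/a$ and that $a_j\le a$ for all $j$. If $\lambda_C<0$, or if some $\kappa_j=1$, then $\zeta\le1/a$.

It remains to treat the case where $\lambda_C=0$ and all $\kappa_j=2$. Then $\zeta=2/a$, and $L_C$ is generated by a section with residue $1$ along $C$. Alignment at $P_j$ says that $p\nmid a_j$ and that $\rho_{P_j}$ is the image in $k$ of the reduced fraction $z_j/z$. It follows that $p\nmid a$. By Lemma \ref{residue} and \eqref{balance}, $\rho_P$ is the image of the reduced fraction $z^+/z$. Thus $L_C$ is aligned at $P$.

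\emph{Case 2: $C$ is not residual.} Then $\lambda_C=t-1$ and
$$\zeta=1-\sum_j\theta_j,\qquad\theta_j:=1-\frac{\kappa_j}{a_j}.$$
By \eqref{aligned}, $\kappa_j=2$ forces $p\mid a_j$, and $L_C$ is aligned at $P$ if $p\mid a$. For each $j$, one of the following holds:
\begin{itemize}
\item $\theta_j=0$, and either $a_j=1$, or $a_j=p=2$;
\item $\theta_j=1/3$, and $a_j=p=3$;
\item $\theta_j\ge1/2$.
\end{itemize}

Suppose first that at least two of the $\theta_j$ are nonzero. We may assume $\zeta>0$. Then $p=3$, exactly two of the $\theta_j$ are nonzero, and one of these is $1/3$. For $p=3$ the only nonzero values of $\theta_j$ below $2/3$ are $1/3$, with $a_j=3$, and $1/2$, with $a_j=2$. All the other $a_j$ equal $1$. Hence either $\zeta=1/3$ and $a\mid3$, or $\zeta=1/6$ and $a\mid6$. In both cases $\zeta\le1/a$.

Suppose next that at most one $\theta_j$ is nonzero. If $t=0$, then $\zeta=a=1$. Otherwise number the children so that $\theta_j=0$ for $j>1$. Then $\zeta=\kappa_1/a_1$, which gives \eqref{claim} if $a=a_1$. If $a\ne a_1$, then \eqref{balance} forces $p=2$ and $z^+/z\equiv\frac12-z_1/z$ modulo $\mathbb Z$. This leaves two possibilities.
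\begin{itemize}
\item The number $a_1$ is odd and $a=2a_1$. Then $\kappa_1=1$, so $\zeta=2/a$. Since $p\mid a$, the line $L_C$ is aligned at $P$.
\item We have $a_1\equiv2\pmod4$ and $a=a_1/2$. Then $\zeta\le1/a$.
\end{itemize}
This proves \eqref{claim}.

As $w_C,d_C\ge0$, we have found $\kappa'\in\{1,2\}$ with
\begin{equation}\label{before}
\Gamma_C+\sum_jR_{C_j}\ge-n_P(3w_C+\kappa'd_C),
\end{equation}
where $\kappa'=2$ only if $L_C$ is aligned at $P$.

We now pass from $C$ to $C^+$. Put $\alpha:=w_C-w_{C^+}$, $\beta:=y_C-y_{C^+}$ and $c:=n_P/(zz^+)$. Then
\begin{align*}
q(\alpha,\beta)+c^2-c(2\alpha+\beta)&=q(\alpha-c,\beta)\ge0,\\
q(\alpha,\beta)+c^2-c(\alpha+2\beta)&=q(\alpha,\beta-c)\ge0 .
\end{align*}
Multiply by $zz^+$ and note that $\beta-\alpha=d_C-d_{C^+}$. For both $i=1$ and $i=2$ we obtain
\begin{equation}\label{edge}
T_P\ge n_P\big(3(w_C-w_{C^+})+i\,(d_C-d_{C^+})+\varepsilon_P\min(d_C,d_{C^+})\big).
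\end{equation}
If $\kappa'=1$ or $\varepsilon_P=0$, add \eqref{edge} with $i=\kappa'$ to \eqref{before}. This proves the lemma with $\kappa=\kappa'$. If $\kappa'=2$ and $\varepsilon_P=1$, take $i=1$ when $d_C\le d_{C^+}$ and $i=2$ otherwise. Either way the sum proves the lemma with $\kappa=1$.
\end{proof}

\begin{proof}[Proof of \eqref{goal}]
Let $C$ lie in the core. For its children $C_1,\dots,C_t$ we use the notation $z_j,a_j,\kappa_j$ as above. Let $u$ be the number of points where $C$ meets the rest of the core, and put $b:=2g_C-2+u\ge-2$. Then $M\cdot C=b+t$.

If $h_C=0$, then $b\ge0$. Indeed, suppose that $C$ is rational. If $u=1$, it could be deleted. If $u=0$, it would be the whole core, although the core contains a component with positive $h$.

Lemma \ref{branch} gives $\Gamma_C+\sum_jR_{C_j}\ge z_C(3\xi'w_C+\zeta'd_C)$, where
$$\xi':=b+2h_C+\sum_j\Big(1-\frac1{a_j}\Big),\qquad\zeta':=2b+3h_C-\lambda_C+\sum_j\Big(2-\frac{\kappa_j}{a_j}\Big).$$
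Clearly $\xi'\ge0$. It remains to show that $\zeta'\ge0$.

If $C$ is not residual, then $\lambda_C=b+t$ by \eqref{degree}, and $\kappa_j\le a_j$ for all $j$ by \eqref{aligned}. Hence $\zeta'\ge b+3h_C\ge0$.

If $C$ is residual, then
$$\zeta'\ge2b+3h_C+2\sum_j\Big(1-\frac1{a_j}\Big).$$
Here $2b+3h_C\ge0$ unless $b=-2$ and $h_C=1$. In that case $C$ is the whole core, so $z_C=m\ge2$. The equation $Z\cdot C=-1$ gives $\sum_jz_j\equiv-1\pmod{z_C}$. Some $z_j$ is therefore not divisible by $z_C$, which means that $a_j\ge2$. Hence $\zeta'\ge-1+1=0$.
\end{proof}

This proves Proposition \ref{p3} and completes the proof of Theorem \ref{main}.

\end{document}
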